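# On the Bethe Ansatz for Affine Temperley–Lieb Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the eigenvalues of the transfer matrix on the finite-dimensional modules for the affine Temperley–Lieb algebra, for every loop parameter $\delta\ne\pm2$ and every twist, roots of unity included. They turn out to be given by the solutions of one Wronskian equation. Each solution belongs to a definite simple module, in which its eigenspace is one-dimensional. This proves the completeness of the Bethe ansatz for the periodic and twisted XXZ chains. At roots of unity we also obtain the binomial degeneracies predicted by Fabricius and McCoy, whenever the Drinfeld polynomial is nondegenerate.

## 1. Introduction

The affine Temperley–Lieb algebra is an algebra of diagrams on a cylinder [8, 14]. It governs the Potts and six-vertex models with periodic boundary conditions, as the algebra of [20] does on a strip. Its simple modules were classified by Green [11], Erdmann and Green [6], and Graham and Lehrer [9]. The applications ask for more than a list of modules: one would like to know the eigenvalues of the transfer matrix on each of them. The Bethe ansatz predicts that each eigenvalue is determined by a polynomial $Q$, whose zeros are the Bethe roots. The completeness problem is to say which $Q$ occur, to show that no eigenvalue is missed, and to find the multiplicities.

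For generic inhomogeneities and twist, completeness follows from the work of Tarasov and Varchenko [19] or from separation of variables [13]. The homogeneous periodic chain is far from generic. For $\delta=\pm2$ it was settled by Mukhin, Tarasov and Varchenko [16]. For other values, Wronskian conditions going back to Pronko and Stroganov [18] are known to remove the unphysical solutions [3, 10], and versions for roots of unity were proposed in [12]. At roots of unity, Fabricius and McCoy [7] found large degeneracies which the Bethe equations do not explain; see also [2, 5, 15]. As far as we know, no completeness theorem covering all these cases has been proved.

This paper gives such a theorem. Write $\delta=v+v^{-1}$ and $f^\pm(x)=f(v^{\pm1}x)$, and let $\varphi$ be the polynomial whose roots are the $n$ inhomogeneities. The homogeneous chain has $\varphi=(x-1)^n$. The simple module with $t=n-2k$ through-strings and twist $\xi$ corresponds to the equation
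$$\varphi=\xi Q^+P^--\xi^{-1}Q^-P^++c\,Q^+Q^-,\qquad \deg Q=k,\quad\deg P\le n-k,\quad \deg c\le t .$$
Every solution gives an eigenvalue on that module, with a one-dimensional eigenspace, and every eigenvalue on every module comes from a solution (Theorem 4.2.1). No further condition on $Q$ is needed. At roots of unity, the factorisations of $c$ determine how often the same eigenvalue recurs with fewer through-strings (Theorem 4.3.2).

After reviewing the algebra and its transfer matrix in §2, we study the functional equation for the eigenvalues in §3. The main idea is to obtain $Q$ as a syzygy of least degree among three polynomials, which makes sense for all values of the parameters. In §4 we compare the solutions with the modules. The use of smoothness there to prove that eigenspaces are one-dimensional follows the strategy of [16].

We do not treat $\delta=\pm2$. Theorem 4.3.2 assumes that $c$ is nondegenerate. This holds for generic $\varphi$, but we do not prove it for the homogeneous chain. Theorem 4.2.1 and its corollaries need no such assumption.

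## 2. Affine Temperley–Lieb Algebras

The aim of §2 is to recall the simple modules and to collect the properties of the transfer matrix that we need. We work over $\mathbb C$ and fix $n\ge2$. Let $A\in\mathbb C^*$, and put $v=-A^2$ and $\delta=v+v^{-1}$. We always assume $v^2\ne1$. Repeated superscripts denote repeated shifts, so that $f^{++}(x)=f(v^2x)$.

### 2.1 The algebra $D_n$

Let $D_n$ be the algebra spanned by the affine $n$-diagrams [11, §2.1], where a contractible loop has value $\delta$. The left factor of a product is drawn on top. We write $E_i$ for the usual generators, and $u$ for the diagram joining each lower point $j$ to the upper point $j+1$.

Diagrams with crossings are read in $D_n$ by Kauffman's rule $\sigma^{\pm1}=A^{\pm1}+A^{\mp1}E$. In $\sigma$, the string from the lower left passes over.

**Definition 2.1.1.** Let $0\le k\le n/2$, $t=n-2k$ and $\xi\in\mathbb C^*$, and put $z=(-A)^t/\xi$. The *standard module* $W(t,\xi)$ is spanned by the annular diagrams from $t$ lower points to $n$ upper points, subject to the following relations.

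(i) Diagrams with fewer than $t$ through-strings are zero.

(ii) If $t>0$, composing below with the $t$-point diagram $u$ multiplies by $z$.

(iii) If $t=0$, a noncontractible loop has value $\xi+\xi^{-1}$.

The dimension of $W(t,\xi)$ is $\binom nk$. We identify the labels $(0,\xi)$ and $(0,\xi^{-1})$. Throughout, $t$ and $k$ are related as above, and so are $t_0$ and $k_0$.

**Proposition 2.1.2** ([9, §2]; see also [6, 11]). *The module $W(t,\xi)$ has a quotient $L(t,\xi)$ which is simple or zero. The nonzero $L(t,\xi)$ form a complete irredundant list of the finite-dimensional simple $D_n$-modules. Every composition factor of the kernel of $W(t,\xi)\to L(t,\xi)$ is some $L(t',\xi')$ with $t'>t$.*

### 2.2 The transfer matrix

**Definition 2.2.1.** Let $w=(w_1,\dots,w_n)$ and $\varphi(x)=\prod_i(x-w_i)$. We call $\varphi$ *admissible* if no $w_i$ is zero and no ratio $w_i/w_j$ equals $v^2$.

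For $S\subseteq\{1,\dots,n\}$, let $H_S$ consist of $n$ vertical strings and one horizontal circle, which passes under the strings in $S$ and over the others. The *transfer matrix* is
$$T(x)=T(x;w)=\sum_S x^{\,n-|S|}\Big(\prod_{i\in S}w_i\Big)H_S\ \in D_n[x].$$

The polynomial $(x-1)^n$ is always admissible. Reading the circle as entering from the lower left, its crossing with string $i$ is
$$x\sigma+w_i\sigma^{-1}=(Ax+A^{-1}w_i)+(A^{-1}x+Aw_i)E. \tag{1}$$
This is a scalar multiple of $R(x/vw_i)$, where
$$R(y)=1+\frac{y-1}{v^{-1}-vy}\,E .$$
The elements $R_i(y)$ satisfy the Yang–Baxter equation. They also satisfy $R(y)R(y^{-1})=1$ and $R(1)=1$.

**Lemma 2.2.2.**

(i) *The coefficients of $T(x)$ commute.*

(ii) *If $\tau_i$ exchanges $w_i$ and $w_{i+1}$, then $R_i(w_i/w_{i+1})\,T(x;w)=T(x;\tau_iw)\,R_i(w_i/w_{i+1})$.*

(iii) *We have $T^+T^-\equiv\varphi^{++}\varphi^{--}\pmod\varphi$.*

(iv) *On $W(t,\xi)$, the constant term of $T(x)$ acts as $(\xi+\xi^{-1})\varphi(0)$, and the coefficient of $x^n$ acts as $\xi v^{-t}+\xi^{-1}v^t$.*

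*Proof.* Parts (i) and (ii) are the standard consequences of the Yang–Baxter equation [1, Chapter 9].

For (iii), we may assume by continuity that the $w_i$ are distinct. By (1), the $i$-th crossing becomes $A^{-1}w_i(1-v^2)$ at $x=vw_i$, and $Aw_i(1-v^{-2})E$ at $x=w_i/v$. Thus $T(vw_i)$ carries string $i$ once round the cylinder, and $T(w_i/v)$ carries it back. In the product, the two crossings with string $j$ cancel in turn, because
$$(vw_i\sigma+w_j\sigma^{-1})(v^{-1}w_i\sigma^{-1}+w_j\sigma)=(v^2w_i-w_j)(v^{-2}w_i-w_j).$$
Hence $T(vw_i)T(w_i/v)=\varphi(v^2w_i)\varphi(v^{-2}w_i)$, which proves (iii).

For (iv), the circle in $H_\emptyset$ slides past every diagram, so we may compute its action on $t$ strings. If $t>0$, all but two of its smoothings lose through-strings, and it acts as $A^tz+A^{-t}z^{-1}$. The same formula holds for $t=0$. Similarly, $H_{\{1,\dots,n\}}$ acts as $A^{-t}z+A^tz^{-1}$. Substituting for $z$ gives (iv). ∎

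An *eigenvalue* of $T$ on a module is a polynomial $\Lambda(x)$ such that $T(x)m=\Lambda(x)m$ for some $m\ne0$ independent of $x$. Its *multiplicity* is the dimension of the joint generalised eigenspace. For admissible $\varphi$, part (ii) shows that the order of the $w_i$ does not matter.

Let $\mathcal B_t$ be the variety of triples $(A,\xi,\varphi)$ with $\varphi$ admissible. For $t=0$ we use the coordinate $\xi+\xi^{-1}$ in place of $\xi$. This variety is smooth and irreducible, of dimension $n+2$. The next lemma lets us use the coefficients of $\varphi$ as parameters even where roots coincide.

**Lemma 2.2.3.** *Near any point of $\mathcal B_t$, the action of $T(x)$ on $W(t,\xi)$ is conjugate to a family of matrices which is holomorphic on $\mathcal B_t$.*

*Proof.* Order the roots $w^0$ at the given point so that equal roots are adjacent. The stabiliser of $w^0$ is generated by certain $\tau_i$. It acts on germs of $W(t,\xi)$-valued functions by
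$$(\tau_if)(w)=R_i(w_{i+1}/w_i)f(\tau_iw).$$
This is a group action by the Yang–Baxter equation and the identity $R(y)R(y^{-1})=1$. It commutes with $T(x)$ by Lemma 2.2.2 (ii), and it is trivial on the fibre at $w^0$ because $R(1)=1$.

Averaging a constant basis therefore gives an invariant basis near $w^0$. The matrix entries of $T(x)$ in this basis are invariant germs, and so are holomorphic functions of $A$, the twist and $\varphi$. ∎

## 3. The Wronskian Equation

In §3 we solve the congruence of Lemma 2.2.2 (iii) for scalar polynomials. We assume from now on that $\varphi$ is admissible.

### 3.1 Syzygies

**Definition 3.1.1.** An *inversion polynomial* is a polynomial $\Lambda$ of degree at most $n$ such that
$$\Lambda^+\Lambda^-\equiv\varphi^{++}\varphi^{--}\pmod\varphi .$$
A *syzygy* of $\Lambda$ is a triple of polynomials $(f_1,f_0,f_{-1})$ with $\Lambda f_0=\varphi^-f_1+\varphi^+f_{-1}$. Its degree is the largest degree of an entry. The *level* of $\Lambda$ is the least degree of a nonzero syzygy.

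The polynomials $\varphi^+$ and $\varphi^-$ are coprime and of degree $n$. The Hilbert–Burch theorem, in the form given in [4], therefore yields the following facts.

If $k$ is the level, then $k\le n/2$, and the syzygies have a basis $F,G$ of degrees $k,n-k$. The syzygies of degree at most $d$ are the $aF+bG$ with $\deg a\le d-k$ and $\deg b\le d-n+k$. Let $s_1,s_0,s_{-1}$ be the columns of the matrix with rows $F,G$, and let $[\ ,\ ]$ denote the determinant. Then
$$[s_1,s_0]=\lambda\varphi^+,\qquad[s_1,s_{-1}]=\lambda\Lambda,\qquad[s_0,s_{-1}]=\lambda\varphi^- \tag{2}$$
for a constant $\lambda\ne0$. Conversely, two rows of degrees at most $k$ and $n-k$ (with $k\le n/2$) which satisfy (2) form such a basis.

We call $(s_1,s_0,s_{-1})$ a *frame*. Any two frames differ by a unique element of the following group $\Gamma_t$. We put $\Gamma_0=GL_2(\mathbb C)$, and for $t>0$ we let $\Gamma_t$ consist of the matrices
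$$\begin{pmatrix}a&0\\ \gamma&b\end{pmatrix},\qquad a,b\in\mathbb C^*,\quad\gamma\in\mathbb C[x],\quad\deg\gamma\le t.$$

**Definition 3.1.2.** A *datum* of level $k$ consists of a matrix $M\in\Gamma_t$ of determinant $1$ and a column $s=(Q,P)^{\mathsf T}$ with $\deg Q\le k$ and $\deg P\le n-k$. We put
$$\nabla f=M^+f^{++},\qquad s_j=\nabla^js,\qquad \varphi_{M,s}=[Ms^+,s^-].$$

**Proposition 3.1.3.** *If $\varphi_{M,s}=\lambda\varphi$ with $\lambda\neq0$, then $\Lambda=\lambda^{-1}[s_1,s_{-1}]$ is an inversion polynomial of level $k$ with frame $(s_1,s_0,s_{-1})$. Every frame of an inversion polynomial of level $k$ arises from a unique datum in this way.*

*Proof.* The operator $\nabla$ is invertible, preserves the degree bounds, and satisfies $[\nabla f,\nabla g]=[f,g]^{++}$. This gives (2). The Plücker identity
$$[s_2,s_0][s_1,s_{-1}]=[s_2,s_1][s_0,s_{-1}]+[s_2,s_{-1}][s_1,s_0]$$
shows that
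$$\Lambda^{++}\Lambda\equiv\varphi^{+++}\varphi^-\pmod{\varphi^+}. \tag{3}$$
This is the congruence of Definition 3.1.1, shifted once.

Conversely, take a frame of an inversion polynomial, so that $\Lambda s_0=\varphi^-s_1+\varphi^+s_{-1}$. By (3),
$$\varphi^-(\Lambda^{++}s_1-\varphi^{+++}s_0)\equiv(\Lambda^{++}\Lambda-\varphi^{+++}\varphi^-)s_0\equiv0\pmod{\varphi^+}.$$
Since $\varphi^-$ and $\varphi^+$ are coprime, the column
$$s_2=(\Lambda^{++}s_1-\varphi^{+++}s_0)/\varphi^+$$
has polynomial entries. It satisfies the same degree bounds, and $[s_2,s_1]=\lambda\varphi^{+++}$.

Thus $(s_2,s_1,s_0)$ and $(s_1,s_0,s_{-1})^{++}$ are both frames for the pair $(\varphi^{++},\Lambda^{++})$, with the same minors. They differ by a unique element of $\Gamma_t$, which has determinant $1$. Writing this element as $M^+$ and taking $s=s_0$ gives the required datum. ∎

### 3.2 The variety of solutions

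A change of frame preserves the diagonal of $M$ if $t>0$, and conjugates $M$ if $t=0$. In either case we may take $M$ lower triangular.

**Definition 3.2.1.** If $M$ has upper left entry $\xi$, we say that $\Lambda$ has *type* $(t,\xi)$. We put
$$\operatorname{Wr}_\xi(Q,P)=\xi Q^+P^--\xi^{-1}Q^-P^+,\qquad\Delta_\xi f=\xi f^--\xi^{-1}f^+,$$
and we let $\mathcal C(t,\xi)$ be the span of the $x^j$ with $0\le j\le t$ and $v^{2j}=\xi^2$.

Every inversion polynomial has exactly one type, given our identification of $(0,\xi)$ with $(0,\xi^{-1})$.

**Proposition 3.2.2.** *The inversion polynomials of type $(t,\xi)$ are precisely the polynomials*
$$\Lambda_Q=\frac{\xi\varphi^-Q^{++}+\xi^{-1}\varphi^+Q^{--}}{Q}, \tag{4}$$
*where $Q$ is monic of degree $k$ and*
$$\varphi=\operatorname{Wr}_\xi(Q,P)+c\,Q^+Q^- \tag{5}$$
*for some $P$ and $c$ with $\deg P\le n-k$ and $\deg c\le t$. Moreover, the following hold.*

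(i) *One may take $c\in\mathcal C(t,\xi)$. Then $Q$ determines $c$, and determines $P$ modulo $Q\,\mathcal C(t,\xi)$.*

(ii) *If $t>0$ or $\xi\ne\pm1$, then $\Lambda_Q$ determines $Q$.*

(iii) *The constant term of $\Lambda_Q$ is $(\xi+\xi^{-1})\varphi(0)$, and its coefficient of $x^n$ is $\xi v^{-t}+\xi^{-1}v^t$.*

*Proof.* Take $M=\begin{pmatrix}\xi&0\\-c&\xi^{-1}\end{pmatrix}$. Then $\varphi_{M,s}$ is the right side of (5), and the first row of the frame is $(\xi Q^{++},Q,\xi^{-1}Q^{--})$. Since $\varphi(0)\neq0$ and $\deg\varphi=n$, equation (5) forces $Q(0)\ne0$ and $\deg Q=k$. The first assertion and (iii) now follow from Proposition 3.1.3.

Two solutions with the same $Q$ give frames with the same first row and the same minors. They therefore differ by a substitution
$$(P,c)\mapsto(P+fQ,\ c-\Delta_\xi f),\qquad\deg f\le t.$$
The operator $\Delta_\xi$ is diagonal on monomials and has kernel $\mathcal C(t,\xi)$ in these degrees. This proves (i).

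If $t>0$, the syzygy of degree $k$ is unique up to a scalar. If $t=0$ and $\xi\ne\pm1$, the eigenvalue $\xi$ of $M$ is simple. This proves (ii). ∎

When $c=0$, the symmetry of (5) shows that $P$ satisfies (4) with $\xi^{-1}$ in place of $\xi$.

**Lemma 3.2.3.** *If $\varphi$ has distinct roots and $|\xi|$ is large, there are at least $\binom nk$ inversion polynomials of type $(t,\xi)$.*

*Proof.* Put $c=0$ and $\tilde P=\xi P$. Then (5) reads $\varphi=Q^+\tilde P^--\xi^{-2}Q^-\tilde P^+$. At $\xi^{-2}=0$ its solutions are the $\binom nk$ factorisations of $\varphi$, and these are nondegenerate because the factors are coprime. They persist for large $|\xi|$, and Proposition 3.2.2 (ii) applies. ∎

Let $\mathcal S_t$ be the set of triples $(A,\varphi,\Lambda)$ with $\Lambda$ an inversion polynomial of level $k$. Having level less than $k$ is a closed condition, so $\mathcal S_t$ is locally closed. We give it the reduced structure.

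**Proposition 3.2.4.** *The variety $\mathcal S_t$ is smooth and irreducible of dimension $n+2$. The type defines a morphism $p:\mathcal S_t\to\mathcal B_t$.*

*Proof.* The dimension of the space of syzygies of degree at most $d$ depends only on $d$ and $k$. These spaces therefore form vector bundles over $\mathcal S_t$, and the frames form a locally trivial principal $\Gamma_t$-bundle.

Proposition 3.1.3 identifies the total space of this bundle with an open subset of the space of all $(A,M,s)$, which is nonempty by Lemma 3.2.3. The formulae in its proof are regular in both directions, so this is an isomorphism of varieties.

The space of all $(A,M,s)$ is smooth and irreducible, of dimension $1+(\dim\Gamma_t-1)+(n+2)$. This proves the first assertion. The second holds because $M_{11}$ (for $t>0$) and $\operatorname{tr}M$ (for $t=0$) are invariant regular functions. ∎

**Definition 3.2.5.** We write $\mu(\Lambda)$ for the length of the fibre of $p$ at $(A,\varphi,\Lambda)$.

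If $t>0$ or $\xi\ne\pm1$, the normalisations in Proposition 3.2.2 give a local slice for the action of $\Gamma_t$. In this case $\mu(\Lambda)$ is the multiplicity of $(Q,P,c)$ as a solution of (5), where $Q$ is monic, $c\in\mathcal C(t,\xi)$, and $P$ is taken modulo $Q\,\mathcal C(t,\xi)$.

**Remark 3.2.6.** The term in $c$ is already needed for $n=2$, $\varphi=(x-1)^2$ and $(t,\xi)=(0,1)$. Here the solutions are $Q=x\pm1$, both with $c=1$.

## 4. Classification of Eigenvalues

By Lemma 2.2.2 (iii), every eigenvalue of $T$ is an inversion polynomial. We first bound the types that occur in a standard module, and then prove the converse.

### 4.1 Eigenvalues on standard modules

**Lemma 4.1.1.** *Suppose that $v$ is not a root of unity and $\xi^2$ is not a power of $v$. Then every eigenvalue on $W(t,\xi)$ has type $(t,\xi)$.*

*Proof.* Let the type be $(t_0,\xi_0)$. Comparing Lemma 2.2.2 (iv) with Proposition 3.2.2 (iii) gives
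$$\xi_0=\xi^{\pm1},\qquad\xi_0v^{-t_0}=(\xi v^{-t})^{\pm1}. \tag{6}$$
The two signs agree, since otherwise $\xi^2$ would be a power of $v$. Hence $t_0=\pm t$, and the labels coincide. ∎

Note that (6) holds for every eigenvalue on $W(t,\xi)$, whatever the parameters.

**Lemma 4.1.2.** *Let the parameters be arbitrary, and let $\Lambda$ be an eigenvalue on $W(t,\xi)$ of type $(t_0,\xi_0)$. Then either $(t_0,\xi_0)=(t,\xi)$, or $t_0>t$. In the second case $\mathcal C(t_0,\xi_0)\ne0$ and $\xi^2$ is a power of $v^2$.*

*Proof.* Under the hypotheses of Lemma 4.1.1 we have $c=0$. There are then nonzero polynomials $Q,P$ of degrees at most $k,n-k$ such that
$$(\xi Q^{++},Q,\xi^{-1}Q^{--})\quad\text{and}\quad(\xi^{-1}P^{++},P,\xi P^{--}) \tag{7}$$
are syzygies of $\Lambda$. Those parameters are dense, and eigenvalues vary continuously. Taking limits in projective space, we find such $Q$ and $P$ for all parameters. Hence $k_0\le k$.

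Suppose $k_0=k$. If $t>0$, the first syzygy in (7) is a scalar multiple of the first row of a frame, so $\xi_0=\xi$. If $t=0$, the labels agree by (6).

Suppose $k_0<k$, and write $\Lambda=\Lambda_{Q_0}$. Both syzygies in (7) have degree less than $n-k_0$, so both are polynomial multiples of $(\xi_0Q_0^{++},Q_0,\xi_0^{-1}Q_0^{--})$. Thus $Q=gQ_0$ and $P=g'Q_0$, where
$$g^{++}=\xi_0\xi^{-1}g,\quad\deg g\le k-k_0,\qquad g'^{++}=\xi_0\xi\,g',\quad\deg g'\le n-k-k_0. \tag{8}$$
It follows that $0\ne gg'\in\mathcal C(t_0,\xi_0)$ and $(g'/g)^{++}=\xi^2g'/g$. ∎

### 4.2 Completeness

**Theorem 4.2.1.** *Let $v^2\ne1$, and let $\varphi$ be admissible.*

(i) *The eigenvalues of $T(x)$ on the finite-dimensional $D_n$-modules are precisely the polynomials $\Lambda_Q$ given by the solutions of (5), as $(t,\xi)$ varies.*

(ii) *If $\Lambda$ has type $(t,\xi)$, then it is an eigenvalue on $L(t,\xi)$. Its multiplicity there is $\mu(\Lambda)$, and its eigenspace is one-dimensional.*

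(iii) *Any other simple module with eigenvalue $\Lambda$ has fewer than $t$ through-strings. There is no such module if $\mathcal C(t,\xi)=0$.*

*Proof.* Let $Z\subset\mathcal B_t\times\mathbb C^{n+1}$ be the set of pairs $(b,\Lambda)$ such that $\Lambda$ is an eigenvalue on the standard module at $b$. It is Zariski closed, since its preimage in the space of ordered roots is closed. We regard $\mathcal S_t$ as a subvariety of the same space by means of $p$.

By Lemma 4.1.1, the closed subset $Z\cap\mathcal S_t$ of $\mathcal S_t$ has dense image in $\mathcal B_t$. It therefore has dimension $n+2$, and Proposition 3.2.4 gives $\mathcal S_t\subseteq Z$. By Lemma 4.1.2, $\mathcal S_t$ is the open subset of $Z$ on which the level equals $k$.

Lemma 3.2.3 now shows that $T$ has $\binom nk=\dim W(t,\xi)$ distinct eigenvalues at some point of $\mathcal B_t$. The same is then true on a dense open subset.

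Fix $(b,\Lambda)\in\mathcal S_t$. Let $\mathcal O$ be the ring of holomorphic germs at $b\in\mathcal B_t$, with maximal ideal $\mathfrak m$. By Lemma 2.2.3, the coefficients of $T$ generate a commutative $\mathcal O$-algebra $\mathcal A$ of matrices over $\mathcal O$. These matrices are diagonalisable on a dense set, so $\mathcal A$ is reduced.

The algebra $\mathcal A$ is a product of local rings, one for each eigenvalue at $b$. By the Nullstellensatz, the factor $\mathcal A_\Lambda$ is the local ring of the reduced space $Z$ at $(b,\Lambda)$. This is the local ring of $\mathcal S_t$, so it is regular of dimension $n+2$.

Let $N$ be the corresponding summand of $\mathcal O^{\binom nk}$. It is free over $\mathcal O$, so it has depth $n+2$ as an $\mathcal A_\Lambda$-module. By the Auslander–Buchsbaum formula it is free over $\mathcal A_\Lambda$. Its rank is one, because the generic eigenvalue is simple.

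The generalised eigenspace of $\Lambda$ in $W(t,\xi)$ is therefore
$$N/\mathfrak mN\cong\mathcal A_\Lambda/\mathfrak m\mathcal A_\Lambda ,$$
which has dimension $\mu(\Lambda)$. This ring is a zero-dimensional complete intersection, so its socle is one-dimensional. The socle is the eigenspace.

By Proposition 2.1.2 and Lemma 4.1.2, every eigenvalue on the kernel of $W(t,\xi)\to L(t,\xi)$ has level less than $k$. The generalised eigenspace of $\Lambda$ thus maps isomorphically to that in $L(t,\xi)$. This proves (ii).

Part (i) follows from (ii), Lemma 2.2.2 (iii) and Proposition 3.2.2. Part (iii) follows from Lemma 4.1.2, since every simple module is a quotient of a standard module. ∎

**Corollary 4.2.2.** *Suppose that $\xi^2$ is not a power of $v^2$, or that $z=\pm1$ and $v$ is not a root of unity. Then the eigenvalues on $W(t,\xi)$ are exactly the inversion polynomials of type $(t,\xi)$. Each has a one-dimensional eigenspace, and $\sum\mu(\Lambda)=\binom nk$.*

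*Proof.* We must exclude $t_0>t$ in Lemma 4.1.2. In the first case the lemma itself does so. In the second case $\xi^2=(-v)^t$, so (6) gives $v^{t_0}\in\{v^t,v^{-t},1,-1\}$. Thus $t_0\in\{0,t\}$. ∎

We now apply this to the XXZ chain with anisotropy $-\delta/2$. The subspace of $(\mathbb C^2)^{\otimes n}$ with $k$ reversed spins is a $D_n$-module on which $T(x)$ is the six-vertex transfer matrix with diagonal twist $z$ [14, 17]. The periodic chain has $z=\pm1$. For generic parameters this module is isomorphic to $W(t,\xi)$. Comparing traces shows that the two have the same composition factors for all parameters.

**Corollary 4.2.3.** *Let $\varphi=(x-1)^n$, let $\delta\neq\pm2$ be real, and let $|z|=1$. Then every $\Lambda$ of type $(t,\xi)$ has $\mu(\Lambda)=1$, and is a nondegenerate eigenvalue in the sector with $k$ reversed spins.*

*In particular, if $v$ is not a root of unity, the transfer matrix of the periodic XXZ chain has simple spectrum in each sector. Its $\binom nk$ eigenvalues are given by the solutions of (5).*

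*Proof.* Write $\alpha,\beta$ for the two coefficients in (1). The six-vertex weights are $\alpha$, $\beta$ and a square root of $\alpha^2+\beta^2+\delta\alpha\beta$. The transfer matrix is a homogeneous polynomial in $\alpha$ and $\beta$, whose coefficients span the same space as those of $T(x)$.

For real $\alpha,\beta,\delta$ and $|z|=1$, the adjoint of this matrix is obtained by exchanging $\alpha$ and $\beta$. The coefficients of $T(x)$ therefore generate a commutative algebra closed under adjoints, and are simultaneously diagonalisable.

Only one composition factor of the sector has eigenvalue $\Lambda$, namely $L(t,\xi)$. By Theorem 4.2.1 (ii), the generalised eigenspace contains a single eigenline, so it has dimension one. The last assertions follow from Corollary 4.2.2. ∎

### 4.3 Degeneracies at roots of unity

In §4.3, $v^2$ has finite order $h\ge2$. We fix $\Lambda$ of type $(t_0,\xi_0)$, where $t_0>0$ and $\mathcal C=\mathcal C(t_0,\xi_0)\ne0$. Let $(Q_0,P_0,c)$ be the corresponding solution of (5), with $c\in\mathcal C$. We determine the multiplicity of $\Lambda$ in the standard modules with fewer through-strings by varying the twist, as in [2, 15].

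**Definition 4.3.1.** We call $c$ the *Drinfeld polynomial* of $\Lambda$. It is *nondegenerate* if
$$c=x^{j}K(x^h),\qquad t_0=j+rh+j',\qquad0\le j,j'<h,$$
where $K$ has degree $r$, has distinct roots, and satisfies $K(0)\ne0$.

Dividing (5) by $Q_0^+Q_0^-$ shows that $c$ is the component of $\varphi/Q_0^+Q_0^-$ on which $f\mapsto f^{++}$ acts as $\xi_0^2$. This is the form in which the polynomial appears in [5, 7].

**Theorem 4.3.2.** *Suppose that $c$ is nondegenerate, and let $t<t_0$. The multiplicity of $\Lambda$ in $W(t,\xi)$ is*
$$\mu(\Lambda)\sum\binom rl ,$$
*where the sum is over $i\in\{0,j\}$, $i'\in\{0,j'\}$ and $l\ge0$ such that $k-k_0=i+i'+lh$ and $\xi=\xi_0v^{-2i}$.*

*In particular, the multiplicity of $\Lambda$ in $W(t_0-2lh,\xi_0)$ is $\mu(\Lambda)\binom rl$.*

*Proof.* If $\xi^2$ is not a power of $v^2$, both sides are zero, so we assume that it is. Put $\xi'=\xi+\varepsilon$ with $\varepsilon\ne0$ small. By Corollary 4.2.2, the eigenvalues on $W(t,\xi')$ correspond, with multiplicities, to the solutions of $\operatorname{Wr}_{\xi'}(Q,P)=\varphi$. We must count the solutions for which $\Lambda_Q\to\Lambda$ as $\varepsilon\to0$.

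*Step 1: the possible limits.* Take a sequence of such solutions. Rescale $Q$ and $P$ separately and pass to a subsequence, so that both have nonzero limits. By the proof of Lemma 4.1.2, these limits are $gQ_0$ and $g'Q_0$, where $g,g'$ satisfy (8). After the rescaling, the equation reads
$$\varepsilon'\,\frac{\varphi}{Q^+Q^-}=\Delta_{\xi'}(P/Q)$$
for some scalar $\varepsilon'$.

The operator $f\mapsto f^{++}$ on rational functions has order $h$. Let $\pi$ be the averaging projection onto its $\xi^2$-eigenspace. On that space, $\Delta_{\xi'}f=(\xi'-\xi^2/\xi')f^-$. By (5) and (8),
$$\pi(P/Q)\to\frac{g'}g,\qquad\pi\Big(\frac\varphi{Q^+Q^-}\Big)\to\pi\Big(\frac{\Delta_{\xi_0}(P_0/Q_0)+c}{g^+g^-}\Big)=\frac{c}{g^+g^-}.$$
Both limits are nonzero, so $\varepsilon'/\varepsilon$ has a finite nonzero limit. We may rescale $P$ so that $\varepsilon'=\varepsilon$, and then
$$c=2g^+g'^-. \tag{9}$$

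Regard $g$, $g'$ and $c$ as binary forms of degrees $k-k_0$, $n-k-k_0$ and $t_0$. By (8) and (9), $gg'$ is a scalar multiple of $c^+$. Let $i$ and $i'$ be the orders of $g$ at $0$ and $\infty$, so that $i\le j$ and $i'\le j'$. Then (8) gives
$$v^{2i}=\xi_0/\xi,\qquad v^{2i'}=\xi v^{-t}/\xi_0v^{-t_0}.$$
We also have $v^{2j}=\xi_0^2$ and $v^{2j'}=(\xi_0v^{-t_0})^{-2}$. Hence (6) forces $i\in\{0,j\}$ and $i'\in\{0,j'\}$.

The other zeros of $c$ are simple, so $g$ and $g'$ are coprime binary forms. Up to scalars, the number of coprime pairs satisfying (8) and (9) is the sum in the statement. It remains to show that each such pair is the limit of exactly $\mu(\Lambda)$ solutions.

*Step 2: the number of solutions near a limit.* Fix such a pair, and put $\nu=(gQ_0,g'Q_0)$. We remove the freedom of rescaling by confining $Q$ to an affine hyperplane through $gQ_0$ which does not contain $0$.

Let $\mathcal N$ be the set of pairs $(g_1Q_1,g_1'Q_1)$ near $\nu$, where $Q_1$ is monic of degree $k_0$ and $g_1,g_1'$ are near $g,g'$ and satisfy (8). The function $\operatorname{Wr}_\xi$ vanishes on $\mathcal N$. Since $g$ and $g'$ are coprime, $\mathcal N$ is a manifold with local coordinates
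$$Q_1\quad\text{and}\quad c_1=2g_1^+g_1'^-\in\mathcal C.$$
Indeed, the linearised multiplication map is onto the forms of degree $t_0$, with kernel spanned by $(g,-g')$, and it respects the eigenspaces of $f\mapsto f^{++}$. Thus $\dim\mathcal N=k_0+\dim\mathcal C$.

Using (8), we compute the derivatives of $\operatorname{Wr}$ at a point of $\mathcal N$:
$$d\operatorname{Wr}_\xi(X,X')=\operatorname{Wr}_{\xi_0}(Q_1,\ g_1X'-g_1'X),\qquad\partial_\xi\operatorname{Wr}_\xi=c_1Q_1^+Q_1^-. \tag{10}$$

By coprimality, $(X,X')\mapsto gX'-g'X$ maps onto the polynomials of degree at most $n-k_0$, with kernel of dimension $k_0+1$. By Proposition 3.2.2 (i), the kernel of $\operatorname{Wr}_{\xi_0}(Q_0,\cdot)$ on these polynomials is $Q_0\mathcal C$. Allowing for the hyperplane, the kernel of $d\operatorname{Wr}_\xi$ at $\nu$ has dimension $k_0+\dim\mathcal C$. It is therefore the tangent space of $\mathcal N$.

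Choose a linear complement to this tangent space. Write a point near $\nu$ as $\nu_1+\varepsilon(X,X')$, with $\nu_1\in\mathcal N$ and $(X,X')$ in the complement. Since $d\operatorname{Wr}_\xi$ is injective on the complement, $(X,X')$ stays bounded along any family of solutions tending to $\nu$.

By (10), the equation $\varepsilon^{-1}\operatorname{Wr}_{\xi+\varepsilon}(Q,P)=\varphi$ extends holomorphically to $\varepsilon=0$, where it becomes
$$\operatorname{Wr}_{\xi_0}(Q_1,P_1)+c_1Q_1^+Q_1^-=\varphi,\qquad P_1=g_1X'-g_1'X .$$
The triple $(Q_1,\ P_1\bmod Q_1\mathcal C,\ c_1)$ is a coordinate system for the unknowns $(\nu_1,X,X')$ when $\nu_1$ is near $\nu$. The limiting equation is thus (5) for the type $(t_0,\xi_0)$. It has exactly one solution with $\nu_1=\nu$, and this has multiplicity $\mu(\Lambda)$.

Multiplicity is conserved under holomorphic perturbation, so exactly $\mu(\Lambda)$ solutions tend to $\nu$. For each of them $Q\to gQ_0$, and so $\Lambda_Q\to\Lambda$ by (4) and (8). ∎

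**Remark 4.3.3.** For fixed $v$, only finitely many types have $\mathcal C\ne0$. For each of them, the solutions with degenerate $c$ form a subset of positive codimension in the family of solutions. Hence all Drinfeld polynomials are nondegenerate when $\varphi$ avoids a certain hypersurface.

For such $\varphi$, Theorems 4.2.1 and 4.3.2 give every eigenvalue on every standard module, with its multiplicity. The multiplicities in the simple modules then follow from the decomposition numbers of [9]. The numbers $\binom rl$ are the weight multiplicities of the multiplets of dimension $2^r$ predicted in [7].
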